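\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,cite}

\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}_q}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\avg}{avg}

\title{The Secure Capacity of Regenerating Codes\\ for Distributed Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A storage node under repair may download much more than it stores, and an eavesdropper can exploit this. This paper asks how much data can be kept secret under exact repair. We determine the complete tradeoff between storage, repair bandwidth and secure message size for linear codes, for all parameters $[n,k,d]$ and any number of nodes whose repairs are observed. With no eavesdropper, this shows that cascade codes are optimal among linear codes for all parameters. When $d=k$, we prove that nonlinear codes do not improve the secure tradeoff. We also determine the secure capacity of minimum storage regenerating codes, linear or not, for all $[n,k,d]$ and every $\{\ell,m\}$-eavesdropper.
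\end{abstract}

\section{Introduction}\label{sec:intro}
Large storage systems spread coded data over many unreliable machines, and must continually rebuild those that fail. In the \emph{regenerating codes} model of Dimakis et al.~\cite{dimakis}, a message is stored on $n$ nodes, each holding $\alpha$ symbols. Any $k$ nodes determine the message, and a failed node is rebuilt from $\beta$ symbols supplied by each of any $d$ others. We require repair to be \emph{exact}: the new node holds the same data as the old one. The two ends of the tradeoff between $\alpha$ and $\beta$ are the minimum storage regenerating (MSR) and minimum bandwidth regenerating (MBR) points.

Repair puts the data at risk. Pawar et al.~\cite{pawar} considered an eavesdropper who sees everything downloaded by some of the nodes. Shah, Rashmi, Ramchandran and Kumar~\cite{shah} refined this to the \emph{$\{\ell,m\}$-eavesdropper}, who reads $\ell$ nodes and also sees the downloads of $m$ of them. They constructed optimal secure MBR codes for all parameters. They also constructed secure MSR codes for $d\ge 2k-2$, proved these optimal for $m\le1$, and noted that the MSR problem is open for $m>2$. Later work solved it for linear codes~\cite{goparaju,rawatnote,rameshwar}.

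Between the two ends much less is known. Even with no eavesdropper, the tradeoff has been determined only for $k\le3$~\cite{sasidharan} and for $d=k$~\cite{tian2026}. For $d>k\ge4$ it has been open for linear codes as well.

This paper establishes the following.
\begin{itemize}
\item \emph{The whole tradeoff for linear codes.} For all $[n,k,d]$, all $(\alpha,\beta)$ and all $\ell=m$, we find the largest message that a linear code can store securely. The case $\ell=m=0$ is the tradeoff for ordinary linear exact-repair codes.
\item \emph{The whole tradeoff for arbitrary codes when $d=k$.} Here the same answer holds without linearity.
\item \emph{The secure capacity of arbitrary MSR codes.} For all $[n,k,d]$ and all $\{\ell,m\}$, it equals $(k-\ell)\bigl(1-\frac1{d-k+1}\bigr)^m\alpha$.
\end{itemize}
We do not determine the whole tradeoff for nonlinear codes with $d>k$, nor for $\ell>m$. In these cases we give codes, but we prove a matching upper bound only for MSR codes.

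Section~\ref{sec:model} gives the model and states the results, and Section~\ref{sec:literature} reviews earlier work. Section~\ref{sec:codes} presents the codes. Section~\ref{sec:MSR} proves the upper bound for MSR codes. Section~\ref{sec:bandwidth} bounds the information that a repair must expose, and Section~\ref{sec:tradeoff} deduces the tradeoff. Section~\ref{sec:discussion} discusses what remains open.

\section{System Model, Approach, and Summary of Results}\label{sec:model}
\subsection{Regenerating Codes}
Fix $1\le k\le d\le n-1$, and write
\[ r=d-k+1 . \]
Symbols belong to a finite field $\F$, and entropies are taken to base $q$. The message $M$ consists of $B^*$ independent uniform symbols. Node $i$ stores $W_i$, which consists of at most $\alpha$ symbols and is a function of $M$ and of an independent random key. Any $k$ nodes must determine $M$; they need not determine the key. For every node $j$ and every set of $d$ other nodes, each of these \emph{helpers} computes at most $\beta$ symbols from its own data, and together these symbols must determine $W_j$. What a helper sends may depend on the set of helpers.

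A code is \emph{linear} if the key is a uniform vector over $\F$ and the stored and transmitted symbols are linear functions of the message and the key. It is an \emph{MSR code} if $\alpha=r\beta$ and every $k$ nodes have joint entropy $k\alpha$. This is the class obtained, as in~\cite{shah}, by feeding message and key symbols to an MSR code of size $k\alpha$.

\subsection{Security from Passive Eavesdroppers}
\subsubsection{Threat Model}
Let $0\le m\le\ell<k$.
\begin{definition}[Security and capacity]
A code is \emph{$\{\ell,m\}$-secure} if, for all sets of nodes $\cL\subseteq\cE$ with $|\cL|=m$ and $|\cE|=\ell$, the message is independent of the data stored in $\cE$ together with all data sent in all repairs of nodes in $\cL$. The \emph{secure capacity} of a class of codes at $(\alpha,\beta)$ is the supremum of $B^*/N$ over all fields, all $N\ge1$, and all $\{\ell,m\}$-secure codes of the class with storage $N\alpha$ and bandwidth $N\beta$.
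\end{definition}
The case $\ell=m$ is the threat model of~\cite{pawar}.

\subsubsection{Summary of Results}
With $r$ fixed, define for integers $k,\mu\ge0$
\begin{equation}\label{eq:params}
\alpha_k(\mu)=\sum_{i=0}^{\mu}\binom ki (r-1)^{\mu-i},\qquad
B_k(\mu)=k\,\alpha_k(\mu)-\binom{k}{\mu+1},
\end{equation}
and for $k\ge1$ put $\beta_k(\mu)=\alpha_{k-1}(\mu-1)$. Here $0^0=1$ and $\alpha_k(-1)=0$. For $1\le\mu\le k$ these are the storage, message size and bandwidth of the cascade code of \emph{mode} $\mu$~\cite{cascade,moulin}. Mode $1$ is the MBR point and mode $k$ is the MSR point.

\begin{thm}[Secure tradeoff]\label{thm:tradeoff}
Let $\ell=m$. For all $[n,k,d]$ and all $(\alpha,\beta)$, the secure capacity of linear codes is
\begin{equation}\label{eq:capacity}
\max\left\{\sum_{\mu=1}^k\xi_\mu B_{k-m}(\mu)\;:\;\xi_\mu\ge0,\ \ \sum_{\mu=1}^k\xi_\mu\alpha_k(\mu)\le\alpha,\ \ \sum_{\mu=1}^k\xi_\mu\beta_k(\mu)\le\beta\right\}.
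\end{equation}
If $d=k$, then \eqref{eq:capacity} is also the secure capacity of the class of all codes.
\end{thm}

\begin{thm}[Secure capacity of MSR codes]\label{thm:MSR}
For all $[n,k,d]$ and all $\{\ell,m\}$, the secure capacity of MSR codes, linear or not, is
\begin{equation}\label{eq:MSR}
(k-\ell)\left(1-\frac1r\right)^{m}\alpha .
\end{equation}
\end{thm}

Being an MSR code is a stronger condition than having $\alpha=r\beta$, and the difference matters as soon as one repair is observed.

\begin{cor}[The regime $\alpha=r\beta$]\label{cor:regime}
Let $\alpha=r\beta$. If $\ell=m$, the secure capacity of linear codes is $\alpha\max_{1\le\mu\le k}B_{k-m}(\mu)/\alpha_k(\mu)$. For every $\ell\ge m\ge1$, the secure capacity of linear codes is strictly larger than \eqref{eq:MSR}.
\end{cor}

\subsubsection{Example}
Take $k=4$, $d=5$ and any $n\ge6$. The four modes have $(\alpha,\beta)=(5,1)$, $(11,4)$, $(15,7)$ and $(16,8)$. With no eavesdropper they store $14$, $40$, $59$ and $64$ symbols, and the capacity of linear codes is
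\[ \min\left\{14\beta,\ \frac{16\alpha+46\beta}{9},\ \frac{44\alpha+49\beta}{17},\ 3\alpha+2\beta,\ 4\alpha\right\}. \]
With $\ell=m=1$ they store $9$, $20$, $24$ and $24$ symbols, and the secure capacity of linear codes is
\[ \min\left\{9\beta,\ \frac{16\alpha+\beta}{9},\ \frac{20\alpha}{11}\right\}. \]
At $\alpha=2\beta$ this equals $20\alpha/11$, whereas MSR codes store at most $3\alpha/2$.

\subsection{Approach}
The upper bounds rest on one observation: once the downloads of a node are known, the other nodes still repair one another, with $k$ and $d$ both reduced by one. Each observed repair thus removes some entropy from the system and some from every node, and the task is to show that it removes enough.

For MSR codes a cut-set argument suffices at each step. Elsewhere on the tradeoff we need a sharp lower bound on what a repair reveals about $k$ nodes (Theorem~\ref{thm:bandwidth}). To prove it for linear codes, we attach a field element $\omega_j$ to each node $j$ and count vector polynomials whose value at $\omega_j$ satisfies the repair equations of node $j$. Counting the zeros of one determinant relates these numbers to one another, and a convex combination of the resulting inequalities is tight.

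\subsection{Notational Conventions}
We write $(x)_+=\max\{x,0\}$, and $\avg$ for a uniform average over the indicated nodes and sets. All upper bounds are proved after restricting the code to $d+1$ nodes, each repaired by the other $d$. \emph{Outside Section~\ref{sec:codes}, the proofs therefore take $n=d+1=k+r$.} We write $S_p^j$ for the data that node $p$ sends to node $j$, and $S^j=(S_p^j)_{p\ne j}$. A set in place of an index denotes the corresponding collection, as in $W_\cK$ or $S_p^\cL$.

The sequence $\alpha_k(\cdot)$ has generating function $(1+x)^k/(1-(r-1)x)$. This gives, for $k\ge1$,
\begin{align}
\alpha_k(\mu)&=(r-1)\alpha_k(\mu-1)+\binom k\mu, &
\alpha_k(\mu)-r\beta_k(\mu)&=\binom{k-1}{\mu},\label{eq:id1}\\
\alpha_{k-1}(\mu)&=\alpha_k(\mu)-\beta_k(\mu), &
B_{k-1}(\mu)&=B_k(\mu)-(k+r-1)\beta_k(\mu).\label{eq:id2}
\end{align}
Moreover $\alpha_k(\mu)=r^k(r-1)^{\mu-k}$ for $\mu\ge k$.

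\section{Related Literature}\label{sec:literature}
\subsection{Exact Repair without Secrecy}
Tian~\cite{tian433} showed that exact repair cannot always meet the cut-set bound of~\cite{dimakis}. For $d=k$, the tradeoff of linear codes was found by Prakash and Krishnan~\cite{prakash}, Elyasi, Mohajer and Tandon~\cite{emt}, and Duursma~\cite{duursma}. Tian~\cite{tian2026} recently proved that nonlinear codes do no better when $d=k$. For $d>k$, Sasidharan et al.~\cite{sasidharan} gave outer bounds that are tight for $k=3$. The best known constructions are the cascade codes of Elyasi and Mohajer~\cite{cascade} and the moulin codes of Duursma, Li and Wang~\cite{moulin}, which have the same parameters. To our knowledge, Theorem~\ref{thm:tradeoff} with $m=0$ is the first proof that they are optimal among linear codes in general.

\subsection{Secure MSR Codes}
The codes of~\cite{shah} store $(k-\ell)(\alpha-m\beta)$ symbols. Rawat et al.~\cite{rawat} proved the upper bound \eqref{eq:MSR} for $m\le1$, and for linear codes with $m=2$. Goparaju et al.~\cite{goparaju} proved it for linear codes and all $m$, using intersections of subspaces. Huang, Parampalli and Xian~\cite{huang} derived entropy identities for general MSR codes, one of which we reprove in Section~\ref{sec:MSR}. Codes attaining \eqref{eq:MSR} were given by Rawat~\cite{rawatnote} for $d=n-1$ and by Rameshwar and Kashyap~\cite{rameshwar} for all $d$. The new part of Theorem~\ref{thm:MSR} is the upper bound for nonlinear codes.

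\subsection{The Secure Tradeoff}
Tandon et al.~\cite{tandon} solved the cases $n\le4$, and observed that secure MBR codes can use less storage than secure MSR codes. Shao et al.~\cite{shao} found the first secure tradeoff with two corner points, for $[7,6,6]$ and $\ell=m=1$. Ye et al.~\cite{ye} showed that, for $d=k=n-1$ and $\ell=m\ge1$, the MBR point is the only corner if and only if $m\ge(d-1)/4$. They also gave sufficient conditions for this when $d>k$. Elmahdy, Kleckler and Mohajer~\cite{elmahdy} constructed secure determinant codes for $d=k$ and asked whether they are optimal among all codes. Theorem~\ref{thm:tradeoff} shows that they are when repairs are observed.

\subsection{Techniques Used}
The codes of Section~\ref{sec:codes} are a reformulation of moulin codes~\cite{moulin}, where the download needed for several failed nodes is also computed. We secure them by the usual subspace argument of secure network coding~\cite{caiyeung}. Section~\ref{sec:dk} uses the conditional copies and the induction of Tian~\cite{tian2026}, which build on~\cite{duursma}; our change there is to keep the joint entropy of a download in place of the sum of the entropies of its parts. Lemma~\ref{lem:profile} uses the classical notion of a minimal polynomial basis~\cite{forney}.

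\section{Codes Secure from Passive Eavesdroppers}\label{sec:codes}
In this section $n\ge d+1$ is arbitrary. For each mode $1\le\mu\le k$ we construct a linear $\{\ell,m\}$-secure code with storage $\alpha_k(\mu)$, bandwidth $\beta_k(\mu)$ and message size
\begin{equation}\label{eq:Bstar}
B^*(\mu)=(k-\ell)\,\alpha_{k-m}(\mu)-\binom{k-m}{\mu+1}+\binom{\ell-m}{\mu+1}.
\end{equation}

\subsection{The Tensor Framework}
Let $U=\F^d$. Give node $i$ the vector $\psi_i=(1,\omega_i,\dots,\omega_i^{d-1})$, where the $\omega_i\in\F$ are distinct, and let $U_\cI$ be the span of $\{\psi_i:i\in\cI\}$. Let $U_0$ be the $(r-1)$-dimensional space of vectors whose first $k$ coordinates are zero. Any $d$ of the $\psi_i$ form a basis of $U$, and $U=U_\cK\oplus U_0$ whenever $|\cK|=k$.

For $u\in U$, define linear maps $\tau\mapsto u\wedge\tau$ from $U^{\otimes\mu}$ to $U^{\otimes(\mu+1)}$ by $u\wedge1=u$ and
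\begin{equation}\label{eq:wedge}
u\wedge\tau=u\otimes\tau-(1\otimes u\wedge)\tau\qquad(\mu\ge1),
\end{equation}
where $1\otimes u\wedge$ leaves the first factor alone and applies $u\wedge$ to the rest. Thus $u\wedge$ inserts $u$ in every position, with alternating signs. Applying \eqref{eq:wedge} twice gives $u\wedge u\wedge\tau=(1\otimes u\wedge u\wedge)\tau$. By induction $u\wedge u\wedge\tau=0$, and so these maps anticommute. Put
\[ T_0=\F,\qquad T_{\mu+1}=U\wedge T_\mu+U_0^{\otimes(\mu+1)},\qquad T_\mu^\cL=\sum_{j\in\cL}\psi_j\wedge T_{\mu-1}. \]
By \eqref{eq:wedge} and induction, $T_{\mu+1}\subseteq U\otimes T_\mu$. For $\cI=\{i_1<\dots<i_e\}$, write $\psi_\cI\wedge\nu=\psi_{i_1}\wedge\dots\wedge\psi_{i_e}\wedge\nu$.

\begin{lem}[A basis]\label{lem:basis}
Fix a set $\cK$ of $k$ nodes and a basis of $U_0$. The tensors $\psi_\cI\wedge\nu$, where $\cI\subseteq\cK$ and $\nu$ is a tensor product of $\mu-|\cI|$ basis vectors of $U_0$, form a basis of $T_\mu$. Hence $\dim T_\mu=\alpha_k(\mu)$, and for $\cL\subseteq\cK$ the codimension of $T_\mu^\cL$ in $T_\mu$ is $\alpha_{k-|\cL|}(\mu)$.
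\end{lem}
\begin{IEEEproof}
These tensors span because $U=U_\cK\oplus U_0$, the maps anticommute, and $U_0\wedge U_0^{\otimes e}\subseteq U_0^{\otimes(e+1)}$. They are independent because the monomial $\psi_{i_1}\otimes\dots\otimes\psi_{i_e}\otimes\nu$ occurs in $\psi_\cI\wedge\nu$ with coefficient one, and in none of the others. By anticommutation, $T_\mu^\cL$ is spanned by the basis tensors with $\cI\cap\cL\ne\emptyset$.
\end{IEEEproof}

\subsection{Encoding}
Let $X=(U\otimes T_\mu)/T_{\mu+1}$, and let $X_M$ be a subspace of $X$ to be chosen below. The message is a linear functional on $X_M$. The encoder extends it uniformly at random to a functional $\Phi$ on $X$, which we also regard as a functional on $U\otimes T_\mu$ vanishing on $T_{\mu+1}$.

Node $i$ stores the restriction of $\Phi$ to $\psi_i\otimes T_\mu$. To repair node $j$, helper $p$ sends the restriction of $\Phi$ to $\psi_p\otimes(\psi_j\wedge T_{\mu-1})$. By Lemma~\ref{lem:basis} and \eqref{eq:id2}, these take $\alpha_k(\mu)$ and $\beta_k(\mu)$ symbols respectively.

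\subsection{Reconstruction, Repair and Security}
\begin{thm}[Reconstruction and repair]\label{thm:works}
Any $k$ nodes determine $\Phi$, and any $d$ helpers repair any node.
\end{thm}
\begin{IEEEproof}
The nodes in $\cK$ know $\Phi$ on $U_\cK\otimes T_\mu+T_{\mu+1}$. Take a basis tensor $\psi_\cI\wedge\nu$ of $T_\mu$ and a vector $u\in U_0$. Repeated use of \eqref{eq:wedge} gives
\[ \psi_\cI\wedge(u\otimes\nu)\equiv(-1)^{|\cI|}\,u\otimes(\psi_\cI\wedge\nu)\pmod{U_\cK\otimes T_\mu}. \]
The left side lies in $T_{\mu+1}$. So these nodes also know $\Phi$ on $U_0\otimes T_\mu$, and hence everywhere.

Any $d$ helpers of node $j$ supply $\Phi$ on $U\otimes(\psi_j\wedge T_{\mu-1})$. For $\tau\in T_\mu\subseteq U\otimes T_{\mu-1}$, this space contains $(1\otimes\psi_j\wedge)\tau$. Since $\psi_j\wedge\tau\in T_{\mu+1}$, equation \eqref{eq:wedge} gives $\Phi(\psi_j\otimes\tau)=\Phi\bigl((1\otimes\psi_j\wedge)\tau\bigr)$.
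\end{IEEEproof}

\begin{thm}[Security]\label{thm:secure}
If $q>\binom n\ell\binom\ell m$, there is a subspace $X_M$ of dimension $B^*(\mu)$ for which the code is $\{\ell,m\}$-secure.
\end{thm}
\begin{IEEEproof}
An eavesdropper with sets $\cL\subseteq\cE$ learns only the restriction of $\Phi$ to
\[ \Omega=U_\cE\otimes T_\mu+U\otimes T_\mu^\cL , \]
which has codimension $(d-\ell)\alpha_{k-m}(\mu)$ in $U\otimes T_\mu$. By \eqref{eq:wedge}, $\Omega$ contains $T_{\mu+1}^\cL$, and it contains $\psi_\cI\wedge1$ for every $\cI\subseteq\cE\setminus\cL$ of size $\mu+1$. Lemma~\ref{lem:basis}, with $\cK\supseteq\cE$, now shows that $T_{\mu+1}$ has dimension at most $\alpha_{k-m}(\mu+1)-\binom{\ell-m}{\mu+1}$ modulo $\Omega$. The image of $\Omega$ in $X$ therefore has codimension at least
\[ (d-\ell)\alpha_{k-m}(\mu)-\alpha_{k-m}(\mu+1)+\binom{\ell-m}{\mu+1}, \]
which equals $B^*(\mu)$ by \eqref{eq:id1}.

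A vector space over $\F$ is not a union of fewer than $q$ proper subspaces. So we can build, one vector at a time, a subspace $X_M$ of dimension $B^*(\mu)$ that meets each of the $\binom n\ell\binom\ell m$ images only in zero. The functional $\Phi$ is uniform, so its restrictions to two subspaces meeting only in zero are independent.
\end{IEEEproof}

For $\ell=m$ we have $B^*(\mu)=B_{k-m}(\mu)$. Placing $\lfloor N\xi_\mu\rfloor$ independent codes of each mode $\mu$ side by side and letting $N\to\infty$ attains \eqref{eq:capacity}.

For $\mu=k$ we have $\alpha=r^k$, $\beta=r^{k-1}$ and $\dim X=d\alpha_k(k)-\alpha_k(k+1)=k\alpha$, so the code is an MSR code. Its message size is $B^*(k)=(k-\ell)r^{k-m}(r-1)^m$, which attains \eqref{eq:MSR}. It remains to prove the upper bounds.

\section{Upper Bound for MSR Codes}\label{sec:MSR}
\begin{IEEEproof}[Proof of Theorem~\ref{thm:MSR}]
Let $\cK$ be any set of $k$ nodes and let $j\in\cK$. The variables $W_i$, $i\in\cK$, are independent, each with entropy $\alpha$. Hence
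\[ \alpha=H(W_j\mid W_{\cK\setminus j})\le\sum_{p\notin\cK}H(S_p^j)\le r\beta=\alpha . \]
As $\cK$ is arbitrary, $H(S_p^j)=\beta$ for all $p\ne j$. It follows that
\[ H(W_j,S^j_{\cK\setminus j})=\alpha+(k-1)\beta=d\beta\ge H(S^j). \]
The pair $(W_j,S^j_{\cK\setminus j})$ is a function of $S^j$, so it determines $S^j$. This fact appears in~\cite{huang}.

Now let $\cL\subseteq\cK\setminus j$. Applying this fact to each node of $\cL$ shows that $W_{\cK\setminus j}$ and $S_j^\cL$ together determine $S^\cL$. Therefore
\begin{align*}
H(W_j\mid S_j^\cL)&=H(W_j\mid W_{\cK\setminus j},S_j^\cL)=H(W_j\mid W_{\cK\setminus j},S^\cL)\\
&\le\sum_{p\notin\cK}H(S_p^j\mid S_p^\cL)
=\sum_{p\notin\cK}\left[H(W_p\mid S_p^\cL)-H(W_p\mid S_p^{\cL\cup j})\right].
\end{align*}
Let $c_i=\avg H(W_p\mid S_p^\cL)$, over $|\cL|=i$ and $p\notin\cL$. Averaging the last inequality gives $c_i\le r(c_i-c_{i+1})$ for $i<k$. Since $c_0=\alpha$, we obtain $c_m\le(1-1/r)^m\alpha$.

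Finally, for $\cL\subseteq\cE\subseteq\cK$ of sizes $m$, $\ell$ and $k$, security and reconstruction give
\[ B^*=H(M\mid W_\cE,S^\cL)\le H(W_\cK\mid W_\cE,S^\cL)\le\sum_{p\in\cK\setminus\cE}H(W_p\mid S_p^\cL). \]
Averaging gives $B^*\le(k-\ell)c_m$, as required.
\end{IEEEproof}

\section{The Information Exposed by a Repair}\label{sec:bandwidth}
This section involves neither a message nor secrecy. A \emph{$(k,r)$ repair system} consists of finite random variables $W_1,\dots,W_n$, with $n=k+r=d+1$, and functions $S_p^j$ of $W_p$ such that $S^j$ determines $W_j$ for every $j$. It is \emph{linear} if $(W_1,\dots,W_n)$ is uniform on a vector space over $\F$ and the $S_p^j$ are linear. Put
\[ a=\avg_pH(W_p),\qquad f=\avg_{|\cK|=k}H(W_\cK),\qquad v=\frac1d\avg_{|\cK|=k,\ j\in\cK}I(W_\cK;S^j). \]

\begin{thm}[Exposure under repair]\label{thm:bandwidth}
For each $1\le t\le k$ there are constants $P,Q\ge0$, depending only on $k$, $r$ and $t$, such that
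\begin{equation}\label{eq:tight}
\beta_k(\mu)=P\,B_k(\mu)-Q\,\alpha_k(\mu)\qquad\text{for }\mu=t-1\text{ and }\mu=t,
\end{equation}
and such that
\begin{equation}\label{eq:facet}
v\ge Pf-Qa
\end{equation}
holds for every linear $(k,r)$ repair system. If $r=1$, it holds for every $(k,r)$ repair system.
\end{thm}

The next three subsections prove this in three cases.

\subsection{The Case $t=k$}
For $j\in\cK$ we have
\[ H(W_j\mid W_{\cK\setminus j})\le I(W_\cK;S^j\mid W_{\cK\setminus j})\le I(W_\cK;S^j)-H(S^j_{\cK\setminus j}). \]
By Han's inequality~\cite{cover}, the average entropy of $k-1$ out of $d$ variables is at least $(k-1)/d$ times their joint entropy. So the average of $H(S^j_{\cK\setminus j})$ is at least $(k-1)v$, and we get $f\le(k-1)a+rv$. This is \eqref{eq:facet} with $P=1/r$ and $Q=(k-1)/r$, and \eqref{eq:tight} follows from \eqref{eq:params} and \eqref{eq:id1}.

\subsection{Arbitrary Systems with $r=1$}\label{sec:dk}
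Here any $k$ nodes determine the remaining one. Thus $f=H(W_1,\dots,W_n)$ and $nkv=\sum_jH(S^j)$. Put $A=na$ and $E=\sum_jH(S^j_{>j}\mid W_{<j})$. We show by induction on $t$ that every such system satisfies
\begin{equation}\label{eq:ordered}
E\ge\binom{t+1}2f-\binom t2A .
\end{equation}
Since $S^j_{>j}$ and $W_{<j}$ determine $W_j$, the chain rule gives
\begin{equation}\label{eq:E}
E=f+\sum_jH(S^j_{>j}\mid W_{\le j})\ge f+\sum_{j<p}H(S_p^j\mid W_{<p}).
\end{equation}
This proves the case $t=1$.

Following~\cite{tian2026}, given $W=(W_1,\dots,W_n)$, draw $Z_1,\dots,Z_n$ independently, with $Z_p$ having the conditional law of $W_{<p}$ given $W_p$. Then $(W_p,Z_p)$ and $(W_p,W_{<p})$ have the same law. Let a subscript $Z$ mean that all entropies are conditioned on $Z=(Z_1,\dots,Z_n)$. We have
\begin{align*}
A_Z&\le\sum_pH(W_p\mid Z_p)=f,\\
f_Z&=f-I(W;Z)\ge f-\sum_pI(W_p;Z_p)=2f-A,\\
E_Z&\le\sum_{j<p}H(S_p^j\mid Z_p)\le E-f,
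\end{align*}
where the second line uses the conditional independence of the $Z_p$, and the third uses \eqref{eq:E}. Conditioning on a value of $Z$ leaves a repair system, so the induction hypothesis gives
\[ E-f\ge E_Z\ge\binom{t+1}2(2f-A)-\binom t2f . \]
This rearranges to \eqref{eq:ordered} for $t+1$.

Now $H(S^j)\ge H(S^j_{<j}\mid W_{>j})+H(S^j_{>j}\mid W_{<j})$. Adding \eqref{eq:ordered} for the given order of the nodes and for its reverse, we obtain
\[ nk\,v\ge t(t+1)f-t(t-1)\,na . \]
For $r=1$ and $s=\mu+1$, the numbers $n\alpha_k(\mu)$, $B_k(\mu)$ and $nk\beta_k(\mu)$ equal $\binom ns$ times $s$, $s-1$ and $s(s-1)$ respectively. With these in place of $na$, $f$ and $nkv$, the left side exceeds the right by $\binom ns(s-t)(s-t-1)$. This gives \eqref{eq:tight}.

\subsection{Linear Systems with $t<k$}
Let $C\subseteq V_1\oplus\dots\oplus V_n$ be the space on which $(W_1,\dots,W_n)$ is uniform, where $V_p$ is its projection to node $p$. The entropy of a linear function is its rank on $C$. Ranks are unchanged by extending the field, so we may fix distinct field elements $\omega_1,\dots,\omega_n$.

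\emph{Step 1: Repair equations.}
Among the symbols of $S^j$, choose $H(S^j)$ that are linearly independent on $C$, and so determine $S^j$. Let $b_{jp}$ be the number of chosen symbols that come from node $p$. Every $c\in C$ satisfies $c_j=\sum_{p\ne j}R_{jp}c_p$, where $R_{jp}:V_p\to V_j$ is a linear function of these $b_{jp}$ symbols. Hence
\[ \varphi_j(z)=z_j-\sum_{p\ne j}R_{jp}z_p \]
defines a linear map $\varphi_j:Y\to V_j$ on $Y=(V_1\oplus\dots\oplus V_n)/C$. It is the identity on $V_j$, so we may regard $V_j$ as a subspace of $Y$. For $p\ne j$ it has rank at most $b_{jp}$ on $V_p$.

For $|\cK|=k$, let $C_\cK=\{c\in C:c_j=0\text{ for all }j\in\cK\}$. Put
\[ b=\avg_{j\ne p}b_{jp},\qquad \kappa=\avg_\cK\dim C_\cK,\qquad\delta=\avg_{\cK,\ j\in\cK}H(S^j\mid W_\cK). \]
Since $db=\avg H(S^j)$ and $f=\dim C-\kappa$, we have
\begin{equation}\label{eq:basic}
v=b-\delta/d,\qquad\dim Y+\kappa=na-f .
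\end{equation}

\emph{Step 2: Counting polynomials.}
For a subspace $Z\subseteq Y$, a set of nodes $\cJ$ and an integer $i\ge0$, let
\[ \cP_i(Z,\cJ)=\{z\in Z[x]:\ \deg z<i,\ \ \varphi_j(z(\omega_j))=0\text{ for all }j\in\cJ\}, \]
where $Z[x]$ denotes the polynomials with coefficients in $Z$. Let $G_i(\cJ)=\dim\cP_i(Y,\cJ)$. Averaging over $|\cK|=k$ and $p\notin\cK$, put
\[ G_i=\avg G_i(\cK),\qquad A_i=\avg\bigl[G_i(\cK)-G_i(\cK\cup p)\bigr],\qquad N_i=\avg\dim\cP_i(V_p,\cK). \]
We claim that
\begin{align}
N_{k+1}&\ge(k+1)a-kb,\label{eq:c1}\\
N_i-N_{i-1}&\le A_i\qquad(i\ge1),\label{eq:c2}\\
rN_i&\le G_i+i\kappa,\label{eq:c3}\\
G_t+t\kappa&\ge tra-krb+k\delta.\label{eq:c4}
\end{align}

For \eqref{eq:c1}, the condition at $\omega_j$ imposes at most $b_{jp}$ constraints on a polynomial with coefficients in $V_p$.

For \eqref{eq:c2}, the map $z\mapsto\varphi_p(z(\omega_p))$ on $\cP_i(Y,\cK)$ has rank $G_i(\cK)-G_i(\cK\cup p)$. On the subspace $\cP_i(V_p,\cK)$ it is evaluation at $\omega_p$, whose kernel is $(x-\omega_p)\cP_{i-1}(V_p,\cK)$.

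For \eqref{eq:c3}, addition maps $\bigoplus_{p\notin\cK}\cP_i(V_p,\cK)$ into $\cP_i(Y,\cK)$. Its kernel consists of polynomials of degree less than $i$ with coefficients in $C_\cK$.

For \eqref{eq:c4}, let $Z=\sum_{p\notin\cK}V_p\subseteq Y$, so that $\dim Z=\sum_{p\notin\cK}\dim V_p-\dim C_\cK$. Let $j\in\cK$. On $\bigoplus_{p\notin\cK}V_p$, the map $\varphi_j$ is a function of $\sum_{p\notin\cK}b_{jp}$ chosen symbols. On $C_\cK$ these symbols have rank $H(S^j\mid W_\cK)$, while $\varphi_j$ vanishes. Hence
\[ \dim\varphi_j(Z)\le\sum_{p\notin\cK}b_{jp}-H(S^j\mid W_\cK). \]
Now average the bound $G_t(\cK)\ge t\dim Z-\sum_{j\in\cK}\dim\varphi_j(Z)$.

From \eqref{eq:c1}--\eqref{eq:c3}, for $0\le i\le t$,
\begin{equation}\label{eq:first}
kb\ge ia-\frac{G_i+i\kappa}r+\sum_{e=i+1}^{k+1}(a-A_e),
\end{equation}
and \eqref{eq:c4} says that
\begin{equation}\label{eq:second}
k\left(b-\frac\delta r\right)\ge ta-\frac{G_t+t\kappa}r .
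\end{equation}

\emph{Step 3: The degree profile.}
The following lemma expresses both right sides through a single nonnegative sequence.

\begin{lem}[Degree profile]\label{lem:profile}
For every set $\cJ$ of $k+1$ nodes there are integers $y_0,\dots,y_{k+1}\ge0$ such that $\sum_sy_s=\dim Y$ and $\sum_ssy_s=\sum_{j\in\cJ}\dim V_j$, and such that for all $i\ge0$,
\[ G_i(\cJ)=\sum_s(i-s)_+\,y_s,\qquad\sum_{p\in\cJ}\bigl[G_i(\cJ\setminus p)-G_i(\cJ)\bigr]\le\sum_{s\le i}s\,y_s . \]
\end{lem}
\begin{IEEEproof}
Let $Y_s\subseteq Y$ consist of the coefficients of $x^s$ in the members of $\cP_{s+1}(Y,\cJ)$, and let $Y_{-1}=0$. Then $\dim Y_s=G_{s+1}(\cJ)-G_s(\cJ)$. Multiplication by $x$ shows that $Y_{s-1}\subseteq Y_s$, and multiples of $\prod_{j\in\cJ}(x-\omega_j)$ show that $Y_{k+1}=Y$. Put $y_s=\dim Y_s-\dim Y_{s-1}$. This gives the formulas for $\sum y_s$ and $G_i(\cJ)$. By interpolation, $G_{k+1}(\cJ)=(k+1)\dim Y-\sum_{j\in\cJ}\dim V_j$, which gives the formula for $\sum sy_s$.

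Fix $i$. For each $s\le i$ in turn, choose $y_s$ members of $\cP_{s+1}(Y,\cJ)$ of degree $s$ whose leading coefficients extend those already chosen to a basis of $Y_s$. Make these polynomials the columns of a matrix $\Gamma(x)$. Their leading coefficients are independent, so $\Gamma$ has a nonzero maximal minor $\chi(x)$, of degree at most $\sum_{s\le i}sy_s$. By cancelling leading coefficients repeatedly, we can write each member of $\cP_{i+1}(Y,\cJ)$ as $\Gamma g$ for a polynomial vector $g$, and $g$ is unique.

Let $p\in\cJ$ and $z\in\cP_i(Y,\cJ\setminus p)$. Then $(x-\omega_p)z\in\cP_{i+1}(Y,\cJ)$, so $(x-\omega_p)z=\Gamma g$. The linear map $z\mapsto g(\omega_p)$ takes values in $\ker\Gamma(\omega_p)$. If $g(\omega_p)=0$, then $z$ is a polynomial combination of the columns of $\Gamma$, and so $z\in\cP_i(Y,\cJ)$. Therefore
\[ G_i(\cJ\setminus p)-G_i(\cJ)\le\dim\ker\Gamma(\omega_p). \]
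After a constant invertible column operation, $\dim\ker\Gamma(\omega_p)$ columns of $\Gamma$ are divisible by $x-\omega_p$. So $\chi$ vanishes to at least this order at $\omega_p$. Summing over $p$ and comparing with $\deg\chi$ finishes the proof.
\end{IEEEproof}

Average $y_s$ over $\cJ$, add $\kappa$ to the term $s=0$, and call the result $\bar y_s$. By Lemma~\ref{lem:profile} and \eqref{eq:basic},
\begin{equation}\label{eq:moments}
\sum_s\bar y_s=na-f,\qquad\sum_ss\,\bar y_s=(k+1)a,
\end{equation}
\[ G_i+i\kappa=\sum_s(i-s)_+\,\bar y_s+A_i,\qquad(k+1)A_i\le\sum_{s\le i}s\,\bar y_s . \]
It follows that
\begin{align*}
(k+1)(G_i+i\kappa)&\le\sum_s\bar y_s\bigl[(k+1-s)(i-s)_++s(i+1-s)_+\bigr],\\
(k+1)\sum_{e=i+1}^{k+1}(a-A_e)&\ge\sum_s\bar y_s\,s(s-i-1)_+ .
\end{align*}
Define
\[ D_i(s)=\frac{(k+1-s)(i-s)_+-(r-1)s(i+1-s)_+}r . \]
Using the identity $is=s(s-1)+s(i+1-s)_+-s(s-i-1)_+$, we turn \eqref{eq:first} and \eqref{eq:second} into
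\begin{align}
k(k+1)\,b&\ge\sum_s\bar y_s\bigl[s(s-1)-D_i(s)\bigr]\qquad(0\le i\le t),\label{eq:I}\\
k(k+1)\left(b-\frac\delta r\right)&\ge\sum_s\bar y_s\bigl[s(s-1)-D_t(s)-s(s-t-1)_+\bigr].\label{eq:II}
\end{align}

\emph{Step 4: Choosing the weights.}
For $0\le s\le k$ let $h(s)=\alpha_k(s-1)/\binom ks$, so that $h(0)=0$ and $h(1)=1/k$. Let $\Delta(s)=h(s+1)-h(s)$. In the identities below, a term with a negative argument has coefficient zero and is omitted. By \eqref{eq:id1},
\begin{equation}\label{eq:h}
(k+1-s)h(s)-(r-1)s\,h(s-1)=s\qquad(0\le s\le k).
\end{equation}
Taking differences gives $(k-s)\Delta(s)=1+rh(s)+(r-1)s\Delta(s-1)$. Taking them again gives, for $1\le s\le k-1$,
\[ (k-s)\bigl[\Delta(s)-\Delta(s-1)\bigr]=2r\Delta(s-1)+(r-1)(s-1)\bigl[\Delta(s-1)-\Delta(s-2)\bigr]. \]
By induction $\Delta$ is positive and increasing, so $h$ is convex. Moreover $\Delta(s)-\Delta(s-1)\ge r\Delta(s-1)/(k-1)$, that is,
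\begin{equation}\label{eq:growth}
\Delta(s-1)\le\frac{k-1}d\,\Delta(s).
\end{equation}

Let $\bar h(s)=\eta+\gamma s$ be the line that agrees with $h$ at $t$ and $t+1$, so that $\gamma=\Delta(t)$. Put
\[ \lambda_0=\frac{\Delta(0)}\gamma,\qquad\lambda_i=\frac{\Delta(i)-\Delta(i-1)}\gamma\quad(1\le i\le t). \]
These weights are positive and sum to one, and $\lambda_t\ge r/d$ by \eqref{eq:growth}. Add the inequalities \eqref{eq:I} with weights $\lambda_0,\dots,\lambda_{t-1},\lambda_t-r/d$, and \eqref{eq:II} with weight $r/d$. By \eqref{eq:basic}, the result is
\begin{equation}\label{eq:combined}
k(k+1)\,v\ge\sum_s\bar y_s\left[s(s-1)-D(s)-\frac rd\,s(s-t-1)_+\right],
\end{equation}
where $D=\sum_i\lambda_iD_i$.

Let $w(s)=\sum_i\lambda_i(i-s)_+$, so that $rD(s)=(k+1-s)w(s)-(r-1)s\,w(s-1)$. For $0\le s\le t+1$ we have $\gamma w(s)=h(s)-\bar h(s)$, because the two sides have the same second differences and both vanish at $t$ and $t+1$. Since $t+1\le k$, equation \eqref{eq:h} shows that on this range $D(s)$ equals the monic quadratic
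\[ \pi(s)=\frac{s-(k+1-s)\bar h(s)+(r-1)s\,\bar h(s-1)}{r\gamma}. \]
In particular $\pi(t+1)=0$ and $\pi(t)=-(r-1)t\lambda_t/r$. Hence
\[ \pi(s)=(s-t-1)(s-s_0),\qquad s_0=t-\frac{(r-1)t\lambda_t}r\le\frac{tk}d . \]
For $s\ge t+2$ we have $D(s)=0$. We also have $(k-1)s\ge(k-1)(t+2)\ge tk\ge ds_0$, which means that $s-s_0\ge rs/d$. Thus, for every integer $s\ge0$,
\[ D(s)+\frac rd\,s(s-t-1)_+\le\pi(s). \]

The bracket in \eqref{eq:combined} is therefore at least
\[ s(s-1)-\pi(s)=\frac{(k\gamma-1-r\eta)s+(k+1)\eta}{r\gamma}, \]
which is affine in $s$. Summing by means of \eqref{eq:moments}, we arrive at
\begin{equation}\label{eq:final}
a\ge\eta\,(ka-f)+\gamma k\,(a-rv).
\end{equation}
This is \eqref{eq:facet} with
\[ P=\frac{-\eta}{kr\gamma},\qquad Q=\frac{1-k(\eta+\gamma)}{kr\gamma}. \]
Both are nonnegative, since convexity gives $\bar h(0)\le h(0)=0$ and $\bar h(1)\le h(1)=1/k$.

Finally, let $s\in\{t,t+1\}$ and substitute $\alpha_k(s-1)$, $B_k(s-1)$ and $\beta_k(s-1)$ for $a$, $f$ and $v$. By \eqref{eq:params} and \eqref{eq:id1}, the left side of \eqref{eq:final} becomes $h(s)\binom ks$ and the right side becomes $\bar h(s)\binom ks$. These are equal, which proves \eqref{eq:tight} and completes the proof of Theorem~\ref{thm:bandwidth}.

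\section{Upper Bound on the Secure Tradeoff}\label{sec:tradeoff}
\begin{IEEEproof}[Proof of Theorem~\ref{thm:tradeoff}]
Consider an $\{m,m\}$-secure code with $B^*>0$ that is linear or has $d=k$. For $0\le i\le m$, averaging over $|\cL|=i$, $p\notin\cL$, sets $\cK\supseteq\cL$ of size $k$, and $j\in\cK\setminus\cL$, put
\[ a_i=\avg H(W_p\mid S^\cL),\qquad f_i=\avg H(W_\cK\mid S^\cL),\qquad v_i=\frac{\avg I(W_\cK;S^j\mid S^\cL)}{d-i}. \]
Then $a_0\le\alpha$ and $v_0\le\beta$. Security and reconstruction give $B^*\le f_m\le f_i\le(k-i)a_i$, so all $a_i$ and $f_i$ are positive. For $i<m$ we have
\begin{equation}\label{eq:steps}
f_{i+1}=f_i-(d-i)v_i,\qquad a_{i+1}\le a_i-v_i .
\end{equation}
The first relation is immediate. The second follows from
\begin{align*}
H(W_p\mid S^\cL,S^j)&\le H(W_p\mid S^\cL)-H(S_p^j\mid S^\cL),\\
\sum_{p\notin\cL\cup j}H(S_p^j\mid S^\cL)&\ge H(S^j\mid S^\cL)\ge I(W_\cK;S^j\mid S^\cL).
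\end{align*}

Given a value of $S^\cL$, the nodes in $\cL$ are constant and the other nodes form a $(k-i,r)$ repair system. If the code is linear, this system is a translate of a linear one. Theorem~\ref{thm:bandwidth}, with $k-i$ in place of $k$, therefore applies to the averages $(a_i,f_i,v_i)$.

Extend $\alpha_j(\cdot)$, $\beta_j(\cdot)$ and $B_j(\cdot)$ to real arguments by linear interpolation between consecutive integers. The identities \eqref{eq:id2} persist. On $[0,j]$ the function $\alpha_j$ is positive, and $B_j$ is positive except that $B_j(0)=0$. Let $\theta$ be the largest number in $[0,k-m]$ such that
\begin{equation}\label{eq:theta}
\frac{f_i}{a_i}\ge\frac{B_{k-i}(\theta)}{\alpha_{k-i}(\theta)}\qquad\text{for all }0\le i\le m .
\end{equation}
Then $\theta>0$, and equality holds in \eqref{eq:theta} for some $i=i^*$. If $\theta<k-m$, this follows from continuity. If $\theta=k-m$, equality holds at $i=m$, where the right side is $k-m$.

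Apply Theorem~\ref{thm:bandwidth} with $t=\lceil\theta\rceil\le k-i$. Its constants satisfy $v_i\ge Pf_i-Qa_i$ and $\beta_{k-i}(\theta)=PB_{k-i}(\theta)-Q\alpha_{k-i}(\theta)$. Since $P,Q\ge0$, inequality \eqref{eq:theta} yields
\begin{equation}\label{eq:ratios}
\frac{v_i}{a_i}\ge\frac{\beta_{k-i}(\theta)}{\alpha_{k-i}(\theta)},\qquad
\frac{v_i}{f_i}\ge\frac{\beta_{k-i}(\theta)}{B_{k-i}(\theta)} .
\end{equation}
With \eqref{eq:steps} and \eqref{eq:id2}, these give for $i<m$
\[ \frac{a_{i+1}}{a_i}\le\frac{\alpha_{k-i-1}(\theta)}{\alpha_{k-i}(\theta)},\qquad
\frac{f_{i+1}}{f_i}\le\frac{B_{k-i-1}(\theta)}{B_{k-i}(\theta)} . \]

Put $\xi=a_0/\alpha_k(\theta)$. The first of these bounds, used for $i<i^*$, gives $a_{i^*}\le\xi\alpha_{k-i^*}(\theta)$. Equality in \eqref{eq:theta} then gives $f_{i^*}\le\xi B_{k-i^*}(\theta)$. The second bound, used for $i\ge i^*$, gives
\[ B^*\le f_m\le\xi B_{k-m}(\theta). \]
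Moreover $\xi\alpha_k(\theta)=a_0\le\alpha$, and $\xi\beta_k(\theta)\le v_0\le\beta$ by \eqref{eq:ratios}. Splitting $\xi$ between the modes $t-1$ and $t$ thus gives a feasible point of \eqref{eq:capacity} with value at least $B^*$. Mode $0$, if it occurs, contributes nothing and is dropped. Section~\ref{sec:codes} showed that \eqref{eq:capacity} is attained.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:regime}]
By \eqref{eq:id1}, every mode has $r\beta_k(\mu)\le\alpha_k(\mu)$. When $\alpha=r\beta$, the bandwidth constraint in \eqref{eq:capacity} is therefore implied by the storage constraint. This proves the first claim.

For the second claim, use the code of mode $k-m$, which has $B^*(k-m)=(k-\ell)r^{k-m}$. For $m\ge1$,
\[ (r-1)^m\alpha_k(k-m)=\sum_{i\le k-m}\binom ki(r-1)^{k-i}<r^k , \]
so $B^*(k-m)/\alpha_k(k-m)>(k-\ell)(1-1/r)^m$.
\end{IEEEproof}

\section{Discussion}\label{sec:discussion}
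For linear codes, observing the repairs of $m$ nodes has a simple effect on the tradeoff. Each corner point keeps its storage and bandwidth, and its message size falls from $B_k(\mu)$ to $B_{k-m}(\mu)$. Higher modes lose a larger share, so the point of least storage moves away from the MSR point. A designer who expects repairs to be observed can save both storage and bandwidth by choosing a lower mode.

Two questions remain. The first is whether nonlinear codes can exceed \eqref{eq:capacity} when $d>k$. Section~\ref{sec:tradeoff} needs linearity only in order to invoke Theorem~\ref{thm:bandwidth}. An entropy proof of \eqref{eq:facet} would therefore settle this for all $m$, but we know no substitute for the determinant in Lemma~\ref{lem:profile}. The second is the tradeoff for $\ell>m$. The message sizes \eqref{eq:Bstar} are optimal at mode $1$, where they equal the cut-set value $\sum_{i=\ell}^{k-1}(d-i)$ of~\cite{pawar,shah}, and at mode $k$ within the class of MSR codes. We have not proved that they give the whole tradeoff.

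\end{document}
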